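# Classical Channel Coexistence With DV-QKD at Every Launch Power Below the Entanglement-Breaking Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a laser, an interferometer and one single-photon detector can generate secret key alongside classical channels at every launch power at which any QKD protocol can. The post-processing is entirely classical, and it also raises the error rate tolerated by six-state hardware from 27.64% to the optimal 1/3. The results are analytic and concern the threshold for a positive key rate; the guaranteed rates are very small.

## Introduction

Quantum Key Distribution (QKD) is far easier to deploy if it can share a fibre with classical traffic. That traffic scatters photons into the quantum band, where filters cannot remove them, and this noise caps the launch power [1]. Hollow core fibre (HCF) greatly weakens the scattering. Alia et al. operated discrete variable QKD (DV-QKD) beside 1.6 Tbps at 0 dBm over 2 km of nested antiresonant HCF [2]. Later work reached 11 dBm over 7.7 km of HCF [3] and 11 Tbps over single-mode fibre [4], and brought entanglement-based and continuous variable systems to HCF [5,6]. Such demonstrations leave open how much power a given fibre can carry before DV-QKD becomes impossible.

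No key survives once the noise makes the link entanglement breaking [7,8]. Mele, Lami and Giovannetti showed that key exists at every lower noise level, using entanglement distillation [9]. Protocols that measure each signal on arrival have stopped well short of this limit. One-way BB84 tolerates a Quantum Bit Error Rate (QBER) of 11% [10]. Two-way advantage distillation [11,12] raises this to 20%, and to 27.64% for the six-state protocol [13], whereas entanglement persists up to 1/3.

The values 20% and 27.64% were recently proved optimal for all classical post-processing with public bases [14–16]. The known ways to pass 27.64% use entangling operations at both ends. Two-qubit codes reach 30% [17], and bilateral CNOT checks followed by advantage distillation [18] reach 1/3 [16].

In this paper, we reach the entanglement-breaking limit with laser pulses and a threshold detector, and also with unmodified six-state hardware. To our knowledge, neither was known to be possible. The new step is that each party keeps its settings secret, multiplies its complex-valued records over a block of rounds, and uses the product to bias one random bit. This replaces the CNOT stage of [16,18] by a classical computation. We build on the Hillery–Zubairy entanglement criterion [19], moment matrices [20], squashing maps [21], noisy pre-processing [22] and Bennett's bright reference pulse [23].

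## Testbed

Fig. 1 shows the testbed, which is a mathematical model. No experiment or simulation is reported.

```
classical Tx (power P) ─┐                       ┌─ classical Rx
                        MUX ─── fibre ─── DEMUX
laser ─ modulators ─────┘                       └─ filter ─ attenuator ─ interferometer ─ detector
       (Alice)                                                (Bob)
```
*Fig. 1: Modelled coexistence link.*

**Link.** Each time bin passes through an independent thermal-loss channel with transmittance $\eta$ and $N$ output noise photons per mode. A coherent state $|\alpha\rangle$ thus becomes a thermal state of mean photon number $N$, displaced by $\sqrt\eta\,\alpha$. Bob's filter selects one mode per bin; wider filters are treated later. The noise grows continuously and strictly with the total classical launch power $P$, and we define $P^*$ by $N(P^*)=\eta$.

Forward Raman scattering is the main example. Let the fibre have length $l$, a common attenuation for all channels, and Raman coefficient $\rho_R$ per unit length and bandwidth in Bob's polarisation. Let $\eta_{\rm in}$ be the transmittance from Alice to the fibre input. A slice $dz$ adds $\rho_RP(z)\,dz/\hbar\omega$ photons per mode. The pump and the quantum signal have suffered the same fibre loss at that point, so

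$$\frac N\eta=\frac P{P^*},\qquad P^*=\frac{\eta_{\rm in}\,\hbar\omega}{\rho_R\,l}. \tag{1}$$

This model describes the undisturbed link only. For security, the eavesdropper Eve may replace the link by any joint operation on all pulses.

**QKD units.** In each round Alice sends an early reference pulse $|\sqrt M\rangle$ and a late weak pulse $|\sqrt\mu\,e^{i\theta}\rangle$, with $\theta$ uniform on $[0,2\pi)$. She records $u_A=e^{-i\theta}$.

Bob delays the early mode $\hat r$, shifts it by an independent uniform phase $\varphi$, and combines it with the late mode $\hat s$ on a tunable coupler. His threshold detector sees

$$\hat c_\varphi=\sqrt{1-\varepsilon}\,\hat s+\sqrt\varepsilon\,e^{i\varphi}\hat r,\qquad 0<\varepsilon\le\tfrac12 .$$

He records $u_B=e^{i\varphi}D$, where $D=1$ for a click and $D=0$ otherwise. In a test round he sets the coupler to detect $\hat s$ alone.

The attenuator, receiver losses and detector efficiency form one mode-independent transmittance $t$, which the security proof hands to Eve. Dark counts are independent and have a calibrated probability $d<1$. The devices are trusted to follow this description, and the public channel is authenticated.

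**Post-processing.** The rounds are divided into $K$ blocks of $m$ rounds.

1. A random set of $\lceil K^{2/3}\rceil$ blocks is used for tests. Bob reveals this set only after all pulses have arrived.
2. From every other block, each party privately draws one raw bit $S=\pm1$ with
$$\Pr[S=\pm1]=\tfrac12\pm\kappa\,\mathrm{Re}(u_1u_2\cdots u_m), \tag{2}$$
where $0<\kappa\le\frac12$ is that party's constant. The records $u_j$ are never disclosed.
3. The parties compare a random sample of $\lceil K^{2/3}\rceil$ raw bits. They abort unless this sample and the test blocks pass check (7) below.
4. They apply two-way parity checks, error correction and privacy amplification to the remaining raw bits.

## Results

All key rates are asymptotic ($K\to\infty$) and hold against general attacks.

**Theorem 1.** *For every $P<P^*$, every nonzero detector efficiency and every $d<1$, the testbed has settings that give a positive secret key rate. For $P\ge P^*$, no QKD protocol over the link has a positive rate.*

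**Theorem 2.** *Every entangled two-qubit state gives a positive secret key rate from single-qubit measurements in three suitably aligned mutually unbiased bases, followed by classical post-processing. In particular, prepare-and-measure six-state hardware gives key on a depolarising channel for every QBER $Q<1/3$.*

Both theorems follow from one criterion. Suppose that in each round each party holds a quantum system of any dimension and has the following two measurements.

- A *key measurement* $\mathcal M$ has a complex outcome $u$ with $|u|\le1$. Its mean operator $L=\int u\,\mathcal M(du)$ satisfies
$$L^\dagger L\le\lambda E \tag{3}$$
for a projector $E$ and a constant $0<\lambda\le1$.
- A *test measurement* has outcome $D\in\{0,1\}$. Its element for $D=1$ is $d\,\mathbb 1+(1-d)E$, with $d<1$ known.

A party needs no test if its systems are in a known independent and identically distributed (i.i.d.) state whatever Eve does. Angle brackets denote single-round averages on the undisturbed i.i.d. link. They serve to fix the parameters and to show that the protocol does not abort.

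**Proposition.** *Let $k=\langle u_Au_B\rangle>0$ and $k'=\langle u_A\bar u_B\rangle\ge0$. Let $a\ge\lambda_A\langle E_A\rangle$ and $b\ge\lambda_B\langle E_B\rangle$ be positive, and suppose that*

$$G=\frac{k^2}{ab}>1. \tag{4}$$

*Then, for any $m$ with $G^m>2^{14}$, steps 1–4 achieve a key rate per round of*

$$R\ \ge\ \frac1{256\,m}\left(k^2\,\frac{\min(a,b)}{\max(a,b)}\right)^{m}. \tag{5}$$

Condition (4) is a violation of a Hillery–Zubairy inequality. Advantage distillation needs such a violation to exceed a fixed constant, and multiplying $m$ records turns $G$ into $G^m$. Two lemmas make this precise. We write $X,Z$ for the Pauli operators.

**Lemma 1.** *There is a quantum channel from a party's $m$ systems to one qubit such that measuring $X$ reproduces the raw bit (2), while the outcome $Z=-1$ has measurement element $\Gamma=2\kappa^2\lambda^mE^{\otimes m}$.*

*Proof.* Put $V=\kappa L^{\otimes m}$. By (2), the measurement elements of the raw bit are $\frac12[\mathbb 1\pm(V+V^\dagger)]$. By (3), $V^\dagger V\le\Gamma/2$. Also $\Gamma\le\mathbb 1/2$, because $\kappa\le\frac12$ and $\lambda\le1$. Define a unital linear map on qubit operators by

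$$|0\rangle\langle0|\mapsto\mathbb 1-\Gamma,\quad|0\rangle\langle1|\mapsto V,\quad|1\rangle\langle0|\mapsto V^\dagger,\quad|1\rangle\langle1|\mapsto\Gamma .$$

Its Choi matrix is positive, since for all vectors $\xi,\zeta$,

$$\langle\xi,(\mathbb 1-\Gamma)\xi\rangle+2\,\mathrm{Re}\langle\xi,V\zeta\rangle+\langle\zeta,\Gamma\zeta\rangle\ \ge\ \tfrac12\big(\|\xi\|-2\|V\zeta\|\big)^2\ \ge\ 0 .$$

The map is therefore completely positive, and it is the adjoint of a channel. It sends $X$ to $V+V^\dagger$ and $|1\rangle\langle1|$ to $\Gamma$. ∎

The joint state of the raw bits and Eve's system depends only on the measurement elements. We may therefore treat the raw bits as $X$ outcomes of these virtual qubits under any attack. Give a pair the Bell labels $(x,z)$ when $X_AX_B=(-1)^x$ and $Z_AZ_B=(-1)^z$.

We use the following result of Gottesman and Lo [12], which extends [10]. In a parity check, the bits are paired at random, and one bit of each pair is kept if Alice's and Bob's parities agree. For an arbitrary joint state, security can be analysed as if the Bell labels had been measured first. Labels $(x,z)$ and $(x',z')$ pass exactly when $x=x'$, and they leave $(x,z\oplus z')$. Suppose the final frequencies of $x=1$ and $z=1$ are at most $e_x,e_z\le\frac12$, except with vanishing probability. Classical processing then yields $1-h(e_x)-h(e_z)$ secret bits per surviving bit, where $h$ is the binary entropy.

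The next lemma is a quantitative case of the known analysis of these checks [12,13].

**Lemma 2.** *Let $0<C\le1$. Suppose that, except with vanishing probability, the protocol either aborts or has labels in which $x=1$ has frequency $(1-C)/2+o(1)$ and $z=1$ has frequency at most $C/64$. Then at least $C^2/64$ secret bits per raw bit can be extracted.*

*Proof.* Let $q_{xz}$ be the label frequencies and put $q=(1-C)/2$. Choose $B=2^j$ with $2\le BC<4$, so that $j\ge1$, and apply $j$ rounds of parity checks.

Up to a common normalisation and $o(1)$ sampling errors, each round squares the four numbers $q_{x0}\pm q_{x1}$. The final bit error frequency therefore satisfies

$$e_x\le\Big(\frac q{1-q}\Big)^B\le e^{-2BC}\le e^{-4}<0.02 .$$

We also have $q_{00}-q_{01}\ge1-q-C/32\ge(1-q)(1-C/16)$. Since $B$ is even,

$$1-2e_z=\frac{(q_{00}-q_{01})^B+(q_{10}-q_{11})^B}{(1-q)^B+q^B}\ \ge\ \frac{1-BC/16}{1.02}>0.72 ,$$

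so $e_z<0.14$. Hence $1-h(e_x)-h(e_z)>0.27$.

Parities agree with probability at least $\frac12$, so each round keeps at least a quarter of the bits. The surviving fraction is at least $B^{-2}>C^2/16$. The product exceeds $C^2/64$, with enough margin to absorb the $o(1)$ terms. ∎

*Proof of the Proposition.* Choose

$$\kappa_A=\frac12\Big(\frac b{\max(a,b)}\Big)^{m/2},\qquad\kappa_B=\frac12\Big(\frac a{\max(a,b)}\Big)^{m/2},$$

and put $\gamma=2\kappa^2\lambda^m$ for each party. On the undisturbed link, (2) gives the raw-bit correlation

$$C=\mathbb E[S_AS_B]=2\kappa_A\kappa_B\,(k^m+k'^m).$$

Since $\kappa_A^2a^m=\kappa_B^2b^m=\kappa_A\kappa_B(ab)^{m/2}$,

$$\gamma_A\langle E_A\rangle^m+\gamma_B\langle E_B\rangle^m\le4\kappa_A\kappa_B(ab)^{m/2}\le2C\,G^{-m/2}<\frac C{64}. \tag{6}$$

In each test block a party computes $W=\prod_{j=1}^m\frac{D_j-d}{1-d}$, and $\overline W$ denotes the average over test blocks. A party with a known i.i.d. state uses $\overline W=\langle E\rangle^m$. Let $\overline C$ be the average of $S_AS_B$ over the disclosed sample. With $\delta=K^{-1/4}$, the check in step 3 is

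$$|\overline C-C|\le\delta,\qquad\gamma_A\overline W_A+\gamma_B\overline W_B\le\frac C{64}-\delta . \tag{7}$$

On the undisturbed link $W$ has mean $\langle E\rangle^m$. By (6), the check then passes with probability tending to one.

Now allow an arbitrary attack. We use Hoeffding's inequalities for independent variables and for sampling without replacement [24]. The first part of (7) samples the classical string $S_AS_B$. So, except with vanishing probability, either the check fails or $x=1$ has frequency $(1-C)/2+o(1)$ on the key blocks.

For the $z$ labels, consider the test outcomes together with virtual $Z$ measurements on the key blocks. All their measurement elements are functions of the projectors $E$. Their joint distribution is thus reproduced by measuring $E$ in every round and then tossing independent local coins. These $E$ outcomes are independent of the choice of test blocks.

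For a given party and block, let $I$ indicate that all $m$ outcomes equal 1. Given the $E$ outcomes, the values $W$ are independent and bounded, with means $I$. Likewise, $Z=-1$ occurs independently in each key block with probability $\gamma I$. By random sampling, the averages of $I$ over the test blocks and over the key blocks agree up to $o(\delta)$.

Each party's frequency of $Z=-1$ is therefore within $\delta/2$ of $\gamma\overline W$, except with vanishing probability. For a party with a known i.i.d. state, this follows directly from independence. A label $z=1$ requires one of the two parties to find $Z=-1$. So, except with vanishing probability, either (7) fails or $z=1$ has frequency at most $C/64$.

The $x$ and $z$ marginals of a Bell measurement equal those obtained from local $X$ and local $Z$ measurements. A union bound thus gives the hypothesis of Lemma 2, and $R\ge C^2/(64m)$. Substituting $C\ge2\kappa_A\kappa_Bk^m$ gives (5). ∎

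To apply the Proposition to the testbed, we need (3) for Bob's receiver. The bound must hold for any number of photons, because Eve controls the reference pulse as well as the signal.

**Lemma 3.** *Bob's key measurement satisfies (3), where $E_B$ projects onto a non-empty late bin and*

$$\lambda_B=\frac{(1-d)^2}{2e\,(1-\varepsilon)} .$$

*Proof.* Let $\Pi_\varphi$ project onto the vacuum of $\hat c_\varphi$. Let $F_j$ project onto $j$ photons in the late bin, and put $\hat n_s=\sum_jjF_j$. The click element is $\mathbb 1-(1-d)\Pi_\varphi$, with $\Pi_\varphi=e^{i\varphi\hat n_s}\Pi_0e^{-i\varphi\hat n_s}$. Averaging it against $e^{i\varphi}$ gives

$$L_B=-(1-d)\sum_{j\ge1}F_{j-1}\Pi_0F_j .$$

The terms have mutually orthogonal supports and mutually orthogonal ranges, and all of them vanish on an empty late bin. They also conserve the total photon number $n$ of the two bins. It is therefore enough to bound each term at fixed $n$.

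In the range of $\Pi_0$, all $n$ photons occupy the undetected output of the coupler. Each of them lies in the late bin independently with probability $\varepsilon$. Thus $\Pi_0F_j\Pi_0=\beta_n(j)\Pi_0$, where $\beta_n(j)=\binom nj\varepsilon^j(1-\varepsilon)^{n-j}$. It follows that

$$\|F_{j-1}\Pi_0F_j\|^2\le\beta_n(j-1)\,\beta_n(j)\le\tfrac12\,\beta_{2n}(2j-1).$$

The last step holds because the product appears twice in the convolution $\beta_{2n}=\beta_n*\beta_n$.

Finally, $\varepsilon\beta_n(i)$ is the probability that success number $i+1$ in Bernoulli trials occurs at trial $n+1$. This is a point probability of a sum of $i+1$ independent geometric variables. Convolution cannot increase the largest point probability, so for all $n$ and all $i\ge1$,

$$\beta_n(i)\le\max_{n'}\beta_{n'}(1)\le\max_{n'}\frac{n'\varepsilon\,e^{-n'\varepsilon}}{1-\varepsilon}\le\frac1{e(1-\varepsilon)} .$$

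Applying this to $\beta_{2n}(2j-1)$ gives the stated $\lambda_B$. ∎

*Proof of Theorem 1.* Alice's source is equivalent to preparing $\sum_n\sqrt{e^{-\mu}\mu^n/n!}\,|n\rangle_A|n\rangle_s$ and measuring $A$ with elements $|\theta\rangle\langle\theta|\,d\theta/2\pi$, where $|\theta\rangle=\sum_ne^{-in\theta}|n\rangle$. The record $u_A=e^{-i\theta}$ has mean operator $L_A=\sum_n|n\rangle\langle n+1|$. So (3) holds with $\lambda_A=1$ and $E_A=\mathbb 1-|0\rangle\langle0|$.

Eve cannot change the i.i.d. state of Alice's systems, and $\langle E_A\rangle=1-e^{-\mu}\le\mu$. We take $a=\mu$.

Bob's test round has the required element $d\,\mathbb 1+(1-d)E_B$. The probability of a non-empty bin is at most its mean photon number, so we take $b=\lambda_B\,t(N+\eta\mu)$.

Set $M=1/(2\varepsilon t\eta)$, and write $y=(1-\varepsilon)t\eta\mu$ and $g=1+tN$. On the undisturbed link, $\hat c_\varphi$ is in a thermal state of mean $tN$, displaced by $\sqrt y\,e^{i\theta}+e^{i\varphi}/\sqrt2$. Hence

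$$\Pr[D=0\mid\theta,\varphi]=\frac{1-d}g\exp\!\Big(-\frac{y+\frac12+\sqrt{2y}\cos(\varphi-\theta)}g\Big).$$

This depends only on $\varphi-\theta$, so $k'=0$. The modified Bessel function satisfies $I_1(v)\ge v/2$, and therefore

$$k=\frac{1-d}g\,e^{-(y+1/2)/g}\,I_1\!\Big(\frac{\sqrt{2y}}g\Big)\ \ge\ \frac{1-d}{g^2}\,e^{-y}\sqrt{\frac y{2e}} .$$

The dark-count factor and the constant $2e$ cancel against $\lambda_B$, leaving

$$G\ \ge\ \frac{(1-\varepsilon)^2\,e^{-2t\eta\mu-4tN}}{N/\eta+\mu}. \tag{8}$$

If $N<\eta$, the right side exceeds 1 for small enough positive $\varepsilon$, $\mu$ and $t$. The attenuator provides such a $t$ for any detector efficiency. The Proposition then gives a positive rate.

The converse is known. If $N\ge\eta$, Eve heterodynes each pulse and resends a coherent state. Its amplitude is $\sqrt\eta$ times her outcome, plus complex Gaussian noise of variance $N-\eta$. This reproduces the link on all coherent states, and hence on all states. The link is then entanglement breaking and has zero secret key capacity [7–9]. ∎

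A wider filter may pass $J$ equally noisy modes per bin, on which the receiver acts identically. The proof of Lemma 3 is then unchanged, with photons counted over all modes. The correlation $k$ gains a factor $g^{1-J}$, and $N$ becomes $JN$ in $b$. Key is therefore obtained whenever $JN<\eta$.

*Proof of Theorem 2.* An entangled two-qubit state $\rho$ has a partial transpose with a negative eigenvalue [25]. By the Schmidt decomposition, we can choose local bases in which the corresponding eigenvector lies in the span of $|01\rangle$ and $|10\rangle$. That $2\times2$ block of the partial transpose has a non-negative diagonal, so its determinant is negative. With $\rho_{ij}=\langle ij|\rho|ij\rangle$ and $c=\langle00|\rho|11\rangle$, this reads

$$|c|^2>\rho_{01}\rho_{10}. \tag{9}$$

We choose the phases of the two vectors $|1\rangle$ so that $c>0$ and $c'=\langle01|\rho|10\rangle\ge0$.

Each party measures in a uniformly random Pauli basis. The six outcomes are $|0\rangle$, $|1\rangle$ and $|v_j\rangle=(|0\rangle+i^j|1\rangle)/\sqrt2$ for $j=0,\dots,3$. They are treated as follows.

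- Outcome $|0\rangle$ is kept, with $u=0$ and $D=0$.
- Outcome $|1\rangle$ is discarded.
- Outcome $|v_j\rangle$ is kept with probability $p$, with $u=i^j$ and $D=1$.

Only "keep" or "discard" is announced. Blocks are formed from the rounds that both parties keep.

The element for "keep" is $T=\frac13\,\mathrm{diag}(1+2p,\,2p)$. The procedure is equivalent to the local filter $T^{1/2}$, followed by a measurement in which $|v_j\rangle$ has element $\frac p3T^{-1/2}|v_j\rangle\langle v_j|T^{-1/2}$. Put $\sigma=2p/(1+2p)$. From

$$\sum_ji^j|v_j\rangle\langle v_j|=2|0\rangle\langle1|,\qquad\sum_j|v_j\rangle\langle v_j|=2\,\mathbb 1 ,$$

we find $L=\sqrt\sigma\,|0\rangle\langle1|$, and the element for $D=1$ is $\mathrm{diag}(\sigma,1)$. The filtered systems thus have key and test measurements with $E=|1\rangle\langle1|$ and $\lambda=d=\sigma$. Both parties run the test.

Let $\tau=\rho_{00}+\sigma(\rho_{01}+\rho_{10})+\sigma^2\rho_{11}$. The filtered state gives

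$$k=\frac{\sigma^2c}\tau,\quad k'=\frac{\sigma^2c'}\tau,\quad a=\frac{\sigma^2(\rho_{10}+\sigma\rho_{11})}\tau,\quad b=\frac{\sigma^2(\rho_{01}+\sigma\rho_{11})}\tau .$$

Here $a,b>0$, because $c>0$ forces $\rho_{11}>0$. Hence

$$G=\frac{c^2}{(\rho_{10}+\sigma\rho_{11})(\rho_{01}+\sigma\rho_{11})},$$

which exceeds 1 for small $\sigma>0$ by (9). A fixed positive fraction of rounds is kept, so the Proposition gives a positive rate.

Sending one of the six states at random is equivalent to measuring half of a Bell pair, with Alice's outcome the complex conjugate of the state sent. A depolarising channel gives $c=(1-2Q)/2$, $\rho_{01}=\rho_{10}=Q/2$ and $\rho_{11}=(1-Q)/2$. Then $G>1$ whenever $0<\sigma<(1-3Q)/(1-Q)$, which is possible for every $Q<1/3$. ∎

Theorem 2 is consistent with the impossibility results of [14–16], which assume that the basis of every round is fixed or public. Here the bases in the key blocks stay secret. Most kept rounds are $|0\rangle$ outcomes, and they mask the rare rounds that carry the signal.

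**Comparison of launch powers.** We give the earlier protocols an ideal single-photon source and noiseless detectors that select rounds with exactly one received photon. The link is a pure loss $\eta/(1+N)$ followed by a quantum-limited amplifier of gain $1+N$. Put $w=N(1+N-\eta)$. The photon-number transitions $0\to0$, $0\to1$, $1\to0$ and $1\to1$ then have probabilities

$$\frac1{1+N},\qquad\frac N{(1+N)^2},\qquad\frac{1+N-\eta}{(1+N)^2},\qquad\frac{\eta+w}{(1+N)^3}.$$

A photon sent in one of two orthogonal modes is therefore received correctly or incorrectly in the ratio $(\eta+w):w$. The QBER in every basis is $Q=w/(\eta+2w)$, which reaches 1/3 exactly at $N=\eta$. Table 1 combines this formula with (1), at the 10.5 dB loss of [2] and in the high-loss limit.

*Table 1: Launch power thresholds on the same Raman-limited link.*

| Protocol | Quantum resources | QBER limit | $P/P^*$ at 10.5 dB | $P/P^*$ as $\eta\to0$ |
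|---|---|---|---|---|
| BB84, one-way [10] | single photons | 11% | 0.15 | 0.141 |
| BB84, optimal with public bases [13,15,16] | single photons | 20% | 0.35 | 0.333 |
| Six-state, optimal with public bases [13,14] | single photons | 27.64% | 0.64 | 0.618 |
| Two-qubit code [17] | entangling operations | 30% | 0.77 | 0.750 |
| Entanglement distillation [9,16] | entangling operations, memory | 1/3 | 1 | 1 |
| **Theorem 2** | **single photons** | **1/3** | **1** | **1** |
| **Theorem 1** | **laser, one threshold detector** | n/a | **1** | **1** |

At high loss, the threshold rises by a factor of 1.618 (2.09 dB) over the optimal public-basis six-state protocol and by 7.1 (8.5 dB) over one-way BB84. If the classical channels have a fixed power and contribute equal noise, the noise limit on their number, and hence on throughput, rises by the same factors. These gains multiply the benefit of HCF, which enters (1) through a smaller $\rho_R$.

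The optical settings needed are moderate. At 10.5 dB loss, take $t=0.1$ and $\varepsilon=\mu=0.01$, so that the reference pulse has about 5600 photons. Equation (8) gives $G>1.04$ at $P=0.9P^*$, and $m=248$ suffices. However, the bound (5) decays exponentially in $m$, and in this example it is far too small to be usable. Table 1 compares thresholds and makes no claim about practical key rates.

## Conclusions

On a single-mode thermal-loss link, DV-QKD with a laser and one threshold detector can coexist with classical channels exactly when $N<\eta$. For forward Raman noise this means $P<\eta_{\rm in}\hbar\omega/(\rho_Rl)$, and no protocol tolerates more. Reaching this limit previously required entangling operations at both ends; we have shown that classical processing of undisclosed settings is enough. The same processing extracts key from every entangled two-qubit state and lifts the six-state threshold from 27.64% to 1/3. Useful finite-size rates in the newly opened power range, and an experimental demonstration, remain open.
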